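\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theoremintro}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ac}{\mathrm{ac}}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\MA}{MA}

\title{Singularity of canonical currents on K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a projective K3 surface, every irrational nef divisor class of self-intersection zero contains a unique closed positive current. We prove that this current is singular with respect to Lebesgue measure, unless it comes from a constant form on a torus by the Kummer construction. This extends Kummer rigidity from the countably many eigenclasses of automorphisms to all irrational boundary classes. The proof applies to recurrent classes on non-projective surfaces as well, and is based on translation-invariant measures on entire curves. We also show that on $(2,2,2)$-surfaces the canonical currents at Liouvillian points have full support.
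\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a complex projective K3 surface and let $\alpha\in\NS(X)_\bR$ be a nonzero nef class with $\alpha^2=0$. If the ray of $\alpha$ is rational, then $\alpha$ comes from a genus one fibration and contains many smooth semipositive forms. If the ray is irrational, then $\alpha$ contains exactly one closed positive current $\eta$, by an argument of Sibony and Verbitsky (see \cite[Thm.~4.3.1]{FT3} and \cite{SSV}). Cantat's eigencurrents of positive entropy automorphisms \cite{Can} are of this kind. When $X$ has Picard rank at least $3$ and no $(-2)$-curves, these currents belong to the continuous family of \emph{canonical currents} of Filip and Tosatti \cite{FT3}.

A basic question is how much of $X$ such a current occupies. In the topological sense there is no uniform answer. Filip and Tosatti \cite{FT4} found canonical currents with gaps in their support. Cao \cite{Cao} recently found eigencurrents with gaps, disproving \cite[Conjecture~7.3]{Tos}.

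In the sense of measure theory, the Kummer rigidity theorem of Cantat--Dupont \cite{CD} and Filip--Tosatti \cite{FT2} says that eigencurrents and the measure of maximal entropy are singular, except for Kummer examples. Its proofs use the ergodic theory of one automorphism, so it concerns only countably many rays. We answer the measure-theoretic question for all irrational rays.

Call a current \emph{singular} if its mass is carried by a set of Lebesgue measure zero. A \emph{Kummer structure} on $X$ is a contraction $X\to A/G$ of $(-2)$-curves, where $A$ is a complex $2$-torus and $G$ is a finite group acting freely outside a finite set. A current on $X$, or its class, is \emph{flat} if it is induced in this way by a $G$-invariant constant semipositive form of rank one on $A$.

\begin{theoremintro}[Singular or flat]\label{thm:main}
Let $X$ be any projective K3 surface, and let $\alpha\in \NS(X)_\bR$ be a nef class with $\alpha^2=0$ that spans an irrational ray. Then the closed positive current in $\alpha$ is either singular or flat.
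\end{theoremintro}

\noindent In particular, if $X$ has no $(-2)$-curves then every irrational canonical current is singular. No Diophantine condition on the ray is needed.

Theorem~\ref{thm:main} is deduced from Theorem~\ref{thm:recurrent}, which applies to any \emph{recurrent} isotropic class on any K3 surface, projective or not. It also gives the following (see Corollary~\ref{cor:ae} for the measure).

\begin{theoremintro}[Transcendental classes]\label{thm:ae}
For almost every pair consisting of a K3 surface $X$ and a nef class $\alpha\in H^{1,1}(X,\bR)$ with $\alpha^2=0$, the class $\alpha$ contains a unique closed positive current, and this current is singular.
\end{theoremintro}

On the surfaces studied in \cite{FT4} we can add two statements. The second has a short proof, and answers a question raised at the end of \cite[\S2.3]{FT4}.

\begin{theoremintro}[Wedge products and supports]\label{thm:wehler}
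Let $X\subset(\mathbb{P}^1)^3$ be a smooth $(2,2,2)$-surface of Picard rank $3$.
\begin{enumerate}
\item The wedge product of any two irrational canonical currents is a singular measure.
\item If an irrational geodesic ray makes arbitrarily deep excursions into the cusps, then the canonical current at its endpoint has full support.
\end{enumerate}
\end{theoremintro}

\noindent So almost every canonical current on such a surface is singular and fully supported, which is the behavior that had been expected of eigencurrents. We do not settle whether the measure of maximal entropy of some non-Kummer automorphism has full support.

Several ideas in the proof come from earlier work. Entire curves along which a Green current is flat were used by Cantat and Dupont \cite{CD}, who obtain them from Pesin theory. The route to a flat orbifold through the equality case of a cohomological inequality is that of \cite{FT2}, although our inequality is different. Dynamics on spaces of entire curves goes back to Gromov \cite{Gro}. The final local computation is a form of one due to Bedford and Burns \cite{BB}; compare also Ghys \cite{Ghy}. The new point is to construct the curves directly from the invariant volume, together with a translation-invariant law. This needs neither Lyapunov exponents nor any regularity of potentials.

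\section{Singularity along recurrent rays}\label{sec:recurrent}

\paragraph{Outline}
We collect facts about currents in \S\ref{ssec:currents}, and about random entire curves in \S\ref{ssec:curves}. In \S\ref{ssec:leaves} we show that a current which is not singular is an average of entire curves. In \S\ref{ssec:flat} we follow these curves, and a transverse family of discs, along the ray. In the limit they form an orthonormal frame for a flat metric.

\subsection{Currents and their absolutely continuous parts}\label{ssec:currents}

\subsubsection{Setup}
Normalize the holomorphic $2$-form of a K3 surface so that $dV=\frac14\Omega\wedge\overline\Omega$ has mass one. In a \emph{Darboux chart}, where $\Omega=dz\wedge dw$, the measure $dV$ is Lebesgue measure. Let $dm$ be Lebesgue measure on $\bC$, and $D_r\subset \bC$ the disc of radius $r$. We view a real $(1,1)$-form $\gamma$ as a Hermitian form, so that $\xi^*\gamma=\gamma(\xi')\,dm$ for a holomorphic curve $\xi$. For a tangent vector $v$ put $\langle v\rangle=\frac i2\,\iota_v\Omega\wedge\overline{\iota_v\Omega}$. Then
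\begin{equation}\label{eq:bracket}
\langle v\rangle(u)=|\Omega(u,v)|^2,\qquad \gamma\wedge\langle v\rangle=\gamma(v)\,dV .
\end{equation}
We write $T_\ac$ for the absolutely continuous part of a current $T$, regarded as a form with $L^1$ coefficients. We write $\MA(T)$ for the non-pluripolar product of $T$ with itself.

\subsubsection{Results that we use}\label{sssec:facts}
\begin{enumerate}
\item[(F1)] A subharmonic function has an $L^1$ Taylor expansion of order two at almost every point. It agrees with a $C^2$ function outside a set of arbitrarily small measure \cite[\S4]{ABC}.
\item[(F2)] Let $c$ be a nef class on a K3 surface with $c^2>0$. The curves orthogonal to $c$ are finitely many $(-2)$-curves, with union $N$, and contracting them gives an orbifold. The class $c$ contains the pullback of a Ricci-flat orbifold K\"ahler metric, which has bounded potentials. Moreover $c=[\kappa']+[D]$, with $\kappa'$ K\"ahler and $D$ an effective $\bR$-divisor supported on $N$. See \cite{KT,CT,FT1}.
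\item[(F3)] If $T$ is a closed positive current in a nef class $c$, then $\int \MA(T)\le c^2$. Suppose that $c^2>0$, that equality holds, and that $\MA(T)\le C\,dV$. Then $T$ is determined by $c$ and $\MA(T)$, and it has minimal singularities \cite[Thms.~A, B]{BEGZ}. By (F2) it has bounded potentials.
\item[(F4)] On a compact K\"ahler manifold there is $\varepsilon_0>0$ such that every holomorphic disc $\xi$ defined on $D_r$, of area less than $\varepsilon_0$, has $\|\xi'(0)\|\le C/r$. The constants are uniform in compact families. A punctured holomorphic disc of finite area extends across the puncture. See \cite[Ch.~4]{MS}.
\end{enumerate}

Let $u$ be plurisubharmonic. By rescaling, $(dd^cu)_\ac$ equals $dd^c$ of the Taylor polynomial in (F1) at almost every point. This polynomial is determined by the values of $u$ on any set of density one. Hence, for $\tilde u$ plurisubharmonic or $C^2$,
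\begin{equation}\label{eq:local}
(dd^cu)_\ac=(dd^c\tilde u)_\ac\quad\text{almost everywhere on }\{u=\tilde u\}.
\end{equation}
It follows that every closed positive current satisfies
\begin{equation}\label{eq:acMA}
T_\ac^2\le \MA(T).
\end{equation}
Indeed, for a bounded potential this follows from mollification and Fatou's lemma. In general, apply the bounded case to $\max(u,-j)$ and use \eqref{eq:local}.

\begin{lemma}[Derivative bound]\label{lem:brody}
Let $\xi$ be a holomorphic map from $D_1$ to a compact K\"ahler manifold $(X,\kappa)$. Suppose that $\xi^*\kappa\le dd^cf$, where $f$ is subharmonic and $\sup f-f(0)\le M$. Then $\|\xi'(0)\|\le C(M)$.
\end{lemma}

\begin{proof}
By Jensen's formula the area of $\xi|_{D_r}$ is at most $CM/\log(1/r)$. Choose $r$ to make this less than $\varepsilon_0$, and apply (F4).
\end{proof}

\begin{lemma}[All or nothing]\label{lem:uc}
Let $\gamma$ be a closed $(1,1)$-form with measurable coefficients on a connected complex surface, and let $F$ be a measurable set. Suppose that $\gamma=0$ outside $F$, and that on $F$ its eigenvalues are locally bounded between two positive constants. Then $F$ or its complement has measure zero.
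\end{lemma}

\begin{proof}
Work in a chart, with balls $B_r$ centered at a point $x$, and put $\delta(r)=r^{-4}|F\cap B_r|$. We claim that
\begin{equation}\label{eq:two}
\delta(r)\le C\delta(2r)^{4/3},\qquad \delta(r)\ge C^{-1}(r/R)^{C}\delta(R)\quad\text{for } r\le R .
\end{equation}

For the first inequality we may rescale so that $r=1$. Write $\gamma=dd^c\phi+\gamma'$ on $B_2$, where $\phi$ is the Newtonian potential of the trace of $\gamma|_{B_2}$, normalized so that $\gamma'$ is trace-free. Then $\|\phi\|_\infty\le C\|\gamma\|_{L^3(B_2)}\le C\delta(2)^{1/3}$. The form $\gamma'$ is closed and anti-self-dual, so its coefficients are harmonic. The mean value property gives $|\gamma'|\le C\delta(2)^{1/3}$ on $B_{3/2}$. If $\chi$ is a cutoff supported in $B_{3/2}$ and equal to $1$ on $B_1$, then
\[
\delta(1)\le C\int\chi\gamma^2=C\int(\phi\,dd^c\chi+\chi\gamma')\wedge\gamma\le C\delta(2)^{4/3}.
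\]

For the second inequality, the Lipschitz function $I(r)=\int_{B_r}\gamma\wedge dd^c|z|^2$ is comparable to $r^4\delta(r)$. For almost every $r$, Stokes' theorem and the comparability of the eigenvalues give
\[
I(r)=\int_{\partial B_r}\gamma\wedge d^c|z|^2\ge C^{-1}rI'(r).
\]
Integrating proves the claim.

Now let $x$ be a density point of the complement of $F$. The first inequality in \eqref{eq:two} makes $\delta(2^{-j})$ decay faster than any exponential in $j$. The second then gives $\delta(R)=0$, for a radius $R$ that is locally uniform in $x$. So every point has a neighborhood in which $F$ is null or conull, and the lemma follows by connectedness.
\end{proof}

\subsection{Stationary curves}\label{ssec:curves}

\subsubsection{Setup}
Our random objects are defined on spaces with a finite measure $P$, whose total mass need not be one.

\begin{definition}[Stationary curve]
A \emph{stationary curve} in $X$ is a random holomorphic map $\xi\colon\bC\to X$ with the following properties. Its law is invariant under translations of $\bC$, the law of $\xi(0)$ is at most $C\,dV$, and $\int\|\xi'(0)\|^2dP<\infty$. Its current $S_\xi$ is defined by
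\[
\int\gamma\wedge S_\xi=\int\gamma(\xi'(0))\,dP .
\]
\end{definition}

The current $S_\xi$ is positive and absolutely continuous. By \eqref{eq:bracket}, if $\xi(0)$ has law $\rho\,dV$, then the value of $S_\xi$ at $y$ is $\rho(y)$ times the conditional mean of $\langle\xi'(0)\rangle$ given $\xi(0)=y$.

If $M$ is a positive translation-invariant function of $\xi$, then the law of $z\mapsto\xi(M^{-1/2}z)$ is again translation-invariant. We refer to this as \emph{rescaling} $\xi$ by $M$.

\begin{lemma}[Pullbacks]\label{lem:stat}
The current $S_\xi$ is closed. Let $T$ be a closed positive current. Then almost surely $\xi^*T$ is defined, and its absolutely continuous part is $T_\ac(\xi')\,dm$. The mean of the measure $\xi^*T$ is $([T]\cdot[S_\xi])\,dm$.
\end{lemma}

\begin{proof}
Let $\chi$ be a test function on $\bC$ with integral one. For a smooth $1$-form $\beta$, invariance gives
\[
\int d\beta\wedge S_\xi=-\int\Big(\int_\bC d\chi\wedge\xi^*\beta\Big)dP .
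\]
This vanishes because the mean of $\xi^*\beta$ has constant coefficients.

Write $T=\theta+dd^c\psi$ with $\theta$ smooth. The function $\psi\circ\xi$ has finite and constant mean. So $\xi^*T$ is almost surely defined, and it has the same mean as $\xi^*\theta$.

Finally, let $u$ be a local potential of $T$. By (F1) and \eqref{eq:local}, almost all of the chart is covered by countably many sets $Z_k$ on which $u=u_k$ and $T_\ac=dd^cu_k$, with $u_k$ of class $C^2$. The preimage under $\xi$ of the remaining null set is almost surely null. Now apply \eqref{eq:local} to $u\circ\xi$ and $u_k\circ\xi$ on $\xi^{-1}(Z_k)$.
\end{proof}

\subsubsection{Limits}\label{sssec:limits}
Let $X_n$ be fibers of a holomorphic family of K3 surfaces over a ball, converging to a fiber $X_\infty$. The family is allowed to be trivial. Choose normalized forms $\Omega_n\to\Omega_\infty$ and K\"ahler forms $\kappa_n\to\kappa_\infty$. Fix a finite atlas of Darboux charts and a subordinate partition of unity $\chi_j$, all depending smoothly on the fiber.

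\begin{lemma}[Compactness]\label{lem:limit}
Let $\xi_n\colon D_{R_n}\to X_n$ be random holomorphic maps, defined on spaces of the same total mass, with $R_n\to\infty$. Assume that:
\begin{enumerate}
\item for all $n$ and $z$, the law of $\xi_n(z)$ is at most $C\,dV$ and $\int\|\xi_n'(z)\|^2dP\le C$;
\item for each $z$ and $R$, the laws of $\xi_n$ and $\xi_n(z+\cdot)$, restricted to $D_R$, differ by $o(1)$ in total variation.
\end{enumerate}
Then a subsequence can be realized on one measure space so that, almost surely, $\xi_n$ converges to a stationary curve $\xi$ in $X_\infty$, locally uniformly outside a discrete set not containing $0$. The same can be done jointly for two such sequences and finitely many tight sequences of random variables.

Suppose further that closed positive currents $T_n$ on $X_n$ converge to $T$, and that $\xi_n^*T_n\to M\,dm$ weakly in probability, with $M\geq 0$ a random variable. Then almost surely $\xi^*T=M\,dm$ outside a discrete set, and $T_\ac(\xi'(0))=M$.
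\end{lemma}

\begin{proof}
Embed the family smoothly in $\bR^N$ and extend $\xi_n$ by zero. By (1) and Rellich's theorem, the laws of $\xi_n$ are tight in $L^1_{\rm loc}(\bC,\bR^N)$. The laws of the area measures $\xi_n^*\kappa_n$ are also tight. By the theorems of Prokhorov and Skorokhod we may assume that both converge almost surely, together with any other tight data.

By (F4), the maps $\xi_n$ converge locally uniformly outside the atoms of mass at least $\varepsilon_0$ of the limiting area measure. These atoms form a discrete set, and the limit $\xi$ extends holomorphically across them. The limiting area measure has mean at most $C\,dm$, so $0$ is almost surely not an atom. Assumptions (1) and (2) show that $\xi$ is a stationary curve.

For the last assertion choose potentials $u_n\to u$ in $L^1_{\rm loc}$ in each chart. Let $\chi$ be a cutoff in the chart, and approximate $\chi u$ in $L^1$ by a continuous function. The bound on the law of $\xi_n(z)$ then shows that $(\chi u_n)\circ\xi_n\to(\chi u)\circ\xi$ in $L^1(P\otimes dm|_{D_R})$. Along a subsequence this convergence holds almost surely in $L^1_{\rm loc}$. Taking $dd^c$ on small discs where $\xi_n\to\xi$ uniformly, we get $\xi^*T=M\,dm$ outside the discrete set.

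By Lemma~\ref{lem:stat}, $T_\ac(\xi'(z))=M$ for almost every $z$. In particular $M$ is a translation-invariant function of $\xi$, and by invariance the equality holds almost surely at $z=0$.
\end{proof}

\subsection{Recurrent classes and their leaves}\label{ssec:leaves}

\subsubsection{Setup}
Let $X$ be any K3 surface and $\alpha\neq0$ a nef class with $\alpha^2=0$. Fix a K\"ahler form $\omega$ with $\alpha\cdot[\omega]=1$.

\begin{definition}[Return sequence]\label{def:return}
A \emph{return sequence} for $\alpha$ consists of surfaces $X_n\to X_\infty$ as in \S\ref{sssec:limits}, isomorphisms $s_n\colon X\to X_n$, and numbers $\lambda_n\to\infty$, such that the limits
\[
a=\lim\lambda_n(s_n)_*\alpha,\qquad b=\lim\lambda_n^{-1}(s_n)_*[\omega]
\]
exist and $a+b$ is nef on $X_\infty$. We call $\alpha$ \emph{recurrent} if it has a return sequence.
\end{definition}

Note that $a^2=b^2=0$ and $a\cdot b=1$. Also $s_n^*\Omega_n$ is $\Omega$ times a constant of modulus one, so $s_n$ preserves volume.

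\begin{theorem}[Rigidity along recurrent rays]\label{thm:recurrent}
A recurrent class $\alpha$ contains a unique closed positive current $\eta$. If $\eta$ is not singular then, for every return sequence, the curves orthogonal to $a+b$ are the exceptional curves of a Kummer structure on $X_\infty$, and $a$ and $b$ are flat for this structure.
\end{theorem}

Fix a return sequence. We first recall Verbitsky's proof of uniqueness. Suppose that $dd^cu$ is the difference of two closed positive currents in $\alpha$, with $\int u\,dV=0$. Then $\lambda_nu\circ s_n^{-1}$ has mean zero, and its Laplacian is a measure of bounded total variation. So it is bounded in $L^1$. Its $L^1$ norm is $\lambda_n\|u\|_{L^1}$, hence $u=0$.

Uniqueness has the following consequence:
\begin{equation}\label{eq:extremal}
S\text{ closed and absolutely continuous},\ \ 0\le S\le C\eta\quad\Longrightarrow\quad S\in\bR_{\ge0}\,\eta .
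\end{equation}
Indeed, $S$ charges no curve, so its class is nef by Demailly's regularization \cite{Dem}. Since $0\le [S]\cdot\alpha\le C\alpha^2=0$, the Hodge index theorem shows that $[S]$ is a multiple of $\alpha$.

From now on assume that $E=\{\eta_\ac\ne0\}$ has volume $p>0$. By \eqref{eq:acMA} and (F3) we have $\eta_\ac^2=0$. So on $E$ we can write $\eta_\ac=\langle W\rangle$ for a measurable nonvanishing vector field $W$.

\begin{proposition}[The leaves of $\eta$]\label{prop:leaves}
There is a stationary curve $\ell$ in $X$ such that:
\begin{enumerate}
\item $\ell(0)$ has law $1_E\,dV$;
\item $\omega(\ell'(Rz))\,dm(z)\to dm$ weakly in probability as $R\to\infty$;
\item $S_\ell=p\,\eta$.
\end{enumerate}
Consequently $\eta$ is absolutely continuous and $\ell^*\eta=0$ almost surely. Moreover $\langle\ell'(0)\rangle=K\eta$ at the point $\ell(0)$, for a random variable $K>0$ with $\int K\,dP=p^2$.
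\end{proposition}

\begin{proof}
Choose a chart $j$ and a point $y\in X_n$ with joint law $\chi_j\,dV$. Choose independently a vector $v$ uniformly on the unit sphere of $\bC^2$. Using the chart, put
\[
\ell_n(z)=s_n^{-1}(y+\lambda_n^{-1/2}zv).
\]
This is defined on a disc of radius comparable to $\lambda_n^{1/2}$. The law of $\ell_n(0)$ is $dV$, and that of $\ell_n(z)$ is at most $C\,dV$. Translating $z$ amounts to a small translation of $y$, so condition (2) of Lemma~\ref{lem:limit} holds. For every smooth semipositive form $\gamma$ on $X$ we have
\begin{equation}\label{eq:dom}
\int\gamma(\ell_n'(z))\,dP\le C\int_X\gamma\wedge\lambda_n^{-1}s_n^*\kappa_n .
\end{equation}
The K\"ahler class of $\lambda_n^{-1}s_n^*\kappa_n$ has bounded intersection with $[\omega]$, and its intersection with $\alpha$ is $O(\lambda_n^{-2})$. So its limits are multiples of $\alpha$, and by uniqueness the limits of these forms are multiples of $\eta$. Lemma~\ref{lem:limit}, for the trivial family $X$, gives a stationary curve $\ell$ such that $\ell(0)$ has law $dV$. By \eqref{eq:dom} and Fatou's lemma $S_\ell\le C\eta$. Since $S_\ell$ is absolutely continuous, $\ell'(0)=0$ almost surely on $\{\ell(0)\notin E\}$.

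We claim that $\ell'(0)\neq0$ almost surely on $\{\ell(0)\in E\}$. We have
\[
\int_E\lambda_n\|Ds_nW\|^2\,dV\le C\lambda_n(s_n)_*\alpha\cdot[\kappa_n]\le C .
\]
So $\lambda_n^{-1/2}\|Ds_n^{-1}(y)\|$ is bounded away from zero in probability on the event $s_n^{-1}y\in E$. For any nonzero matrix $L$, the probability that $\|Lv\|<\varepsilon\|L\|$ is $O(\varepsilon^2)$. Therefore $\|\ell_n'(0)\|$ is bounded away from zero in probability on $\{\ell_n(0)\in E\}$. All the points $\ell_n(0)$ have law $dV$, so by Lusin's theorem $1_E(\ell_n(0))\to1_E(\ell(0))$ in probability. The claim follows.

By invariance, $\ell'(0)\ne0$ almost surely on the set of nonconstant curves. Restricting $P$ to this invariant set gives (1). Let $M$ be the conditional mean of $\omega(\ell'(0))$ with respect to the $\sigma$-algebra of invariant sets. It is positive and finite. Rescale $\ell$ by $M$. Then (1) is unchanged, $\int\omega(\ell'(0))\,dP=p$, and (2) follows from the mean ergodic theorem.

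The contribution of the invariant set $\{M>1/k\}$ to the new current $S_\ell$ is a multiple of $\eta$, by \eqref{eq:extremal}. Letting $k\to\infty$, so is $S_\ell$. Since $[S_\ell]\cdot[\omega]=p$, we get (3).

Lemma~\ref{lem:stat} now gives $\ell^*\eta=0$. By (1) and (3), the conditional mean of $\langle\ell'(0)\rangle$ given $\ell(0)\in E$ is $p\eta$. As $\eta$ has rank one, $\langle\ell'(0)\rangle=K\eta$, where $K$ has conditional mean $p$. Hence $\int K\,dP=p^2$.
\end{proof}

\subsection{The limit is flat}\label{ssec:flat}

\begin{proof}[Proof of Theorem~\ref{thm:recurrent}]
Put $\eta_n=\lambda_n(s_n)_*\eta$ and $\omega_n=\lambda_n^{-1}(s_n)_*\omega$. After passing to a subsequence, these converge to closed positive currents $\eta^+\in a$ and $\eta^-\in b$ on $X_\infty$. Let $\Theta=\eta^++\eta^-$.

\smallskip
\emph{Step 1: two curves through each point.}
Fix a finite Darboux atlas of $X$ with a partition of unity $\chi_j$. In the $j$-th chart choose a constant vector $\nu_j$ with $\eta(\nu_j)>0$ almost everywhere on $E$. All but countably many directions will do. Given the curve $\ell$ of Proposition~\ref{prop:leaves}, put $x=\ell(0)$, choose $j$ with probability $\chi_j(x)$, and let $M=\eta_x(\nu_j)$. Define
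\[
\xi_n(z)=s_n(x+\lambda_n^{-1/2}z\nu_j),\qquad \zeta_n(z)=s_n\big(\ell(\lambda_n^{1/2}z)\big).
\]
These curves pass through the same point $s_n(x)$, whose law is at most $dV$. Moreover
\begin{equation}\label{eq:angle}
|\Omega_n(\xi_n'(0),\zeta_n'(0))|^2=|\Omega(\nu_j,\ell'(0))|^2=KM .
\end{equation}

Both sequences satisfy the assumptions of Lemma~\ref{lem:limit}. For $\xi_n$, the mean of $\|\xi_n'(z)\|^2$ is at most $C[\omega_n]\cdot[\kappa_n]$, and asymptotic invariance follows from the continuity of translations in $L^1$, applied to $\chi_j1_E$. The law of $\zeta_n$ is exactly invariant, and its current is $p\eta_n$, which has bounded mass.

We have, weakly in probability,
\[
\xi_n^*\eta_n\to M\,dm,\qquad \xi_n^*\omega_n\to0,\qquad \zeta_n^*\eta_n=0,\qquad \zeta_n^*\omega_n\to dm .
\]
For the first, $\eta$ is absolutely continuous, so $\xi_n^*\eta_n$ almost surely has density $\eta_{x+\lambda_n^{-1/2}z\nu_j}(\nu_j)$. We again use the continuity of translations in $L^1$. The second measure has density $O(\lambda_n^{-2})$. The last two statements come from Proposition~\ref{prop:leaves}.

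Apply Lemma~\ref{lem:limit} jointly to $(\xi_n,\zeta_n,K,M)$. We obtain stationary curves $\xi,\zeta$ in $X_\infty$, on a space of mass $p$. They pass through a common point $y=\xi(0)=\zeta(0)$, whose law is $\rho\,dV$ with $0\le\rho\le1$. Outside discrete sets,
\begin{equation}\label{eq:flatcurves}
\xi^*\Theta=M\,dm,\qquad\zeta^*\Theta=dm .
\end{equation}
Put $u=M^{-1/2}\xi'(0)$ and $v=\zeta'(0)$. Almost surely, at the point $y$,
\[
\eta^+_\ac(u)=\eta^-_\ac(v)=1,\qquad\eta^+_\ac(v)=\eta^-_\ac(u)=0,\qquad|\Omega_\infty(u,v)|^2=K .
\]
By \eqref{eq:bracket} this means that, at $y$,
\begin{equation}\label{eq:frame}
\eta^+_\ac=K^{-1}\langle v\rangle,\qquad\eta^-_\ac=K^{-1}\langle u\rangle,\qquad\Theta_\ac^2=2K^{-1}dV .
\end{equation}
In particular $K=k(y)$ for a measurable function $k$ on $F=\{\rho>0\}$.

\smallskip
\emph{Step 2: equality in cohomology.}
By (F3), \eqref{eq:acMA}, \eqref{eq:frame} and the Cauchy--Schwarz inequality,
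\[
2=(a+b)^2\ge\int\MA(\Theta)\ge2\int_F\frac{dV}{k}\ge2\int_F\frac{\rho\,dV}{k}=2\int\frac{dP}{K}\ge\frac{2p^2}{\int K\,dP}=2 .
\]
So equality holds throughout. We conclude that
\begin{equation}\label{eq:equality}
K=p,\qquad\rho=1_F,\qquad\MA(\Theta)=\Theta_\ac^2=2p^{-1}1_F\,dV .
\end{equation}
By (F3), $\Theta$ has bounded potentials. Hence so do $\eta^+$ and $\eta^-$, and the classes $a,b$ are nef. The measures in \eqref{eq:flatcurves} have no atoms, so those identities hold on all of $\bC$.

\smallskip
\emph{Step 3: the set $F$ has full measure.}
Rescale $\xi$ by the invariant function $M$, so that $\xi'(0)=u$ and $\xi^*\Theta=dm$. The mean of $\|u\|^2$ is finite by \eqref{eq:frame} and \eqref{eq:equality}, so $\xi$ is still a stationary curve. The same two formulas give
\[
\gamma:=1_F\Theta_\ac=p^{-1}(S_\xi+S_\zeta),
\]
so $\gamma$ is closed.

Let $N$, $\kappa'$ and $D$ be as in (F2) for the class $a+b$. Write $\kappa'+[D]=\Theta+dd^c\psi$. Since $\Theta$ has bounded potentials, $\psi$ is bounded above, and it is locally bounded outside $N$. If $y\notin N$ then
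\[
\xi^*\kappa'\le dm+dd^c(\psi\circ\xi),
\]
and similarly for $\zeta$. By Lemma~\ref{lem:brody}, $\|u\|$ and $\|v\|$ are bounded as long as $y$ stays in a compact subset of $X_\infty\setminus N$.

So $\gamma$ is locally bounded outside $N$, and $\gamma^2=2p^{-1}dV$ on $F$. Lemma~\ref{lem:uc} applies on the connected surface $X_\infty\setminus N$. Since $F$ has volume $p>0$, it has full measure. Thus $p=1$.

\smallskip
\emph{Step 4: smoothness.}
For $t>0$ the class $ta+t^{-1}b$ is nef, has square $2$, and is orthogonal to the same curves as $a+b$. By \eqref{eq:frame}, the absolutely continuous part of $t\eta^++t^{-1}\eta^-$ has square $2\,dV$. By \eqref{eq:acMA} and (F3), this current is the Ricci-flat orbifold metric in its class. Using two values of $t$, we see that $\eta^\pm$ are smooth forms on the orbifold $Y$ obtained by contracting $N$. They have rank one, and $\eta^+\wedge\eta^-=dV$.

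\smallskip
\emph{Step 5: flatness.}
On $X_\infty\setminus N$, the kernel of the closed form $\eta^+$ defines a smooth foliation with holomorphic leaves. Choose Darboux coordinates $(z,w)$ in which the leaves are graphs $w=\varphi(z,\tau)$ with $\varphi(0,\tau)=\tau$. Put $g=\eta^+(\partial_w)>0$.

By \eqref{eq:frame}, invariance and continuity, almost every curve $\zeta$ satisfies $\eta^+=\langle\zeta'\rangle$ at all of its points outside $N$. So it parametrizes leaves, and $g\circ\zeta=|(z\circ\zeta)'|^2$. Hence the Laplacian of $\log g$ along the leaves vanishes at almost every point, and therefore everywhere.

The form $\eta^+$ is closed, so it is invariant under holonomy:
\[
g(z,\varphi(z,\tau))\,\big(|\varphi_\tau|^2-|\varphi_{\bar\tau}|^2\big)=g(0,\tau).
\]
Both $\varphi_\tau$ and $\varphi_{\bar\tau}$ are holomorphic in $z$, and $\varphi_\tau\neq0$. It follows that $\log(1-|\varphi_{\bar\tau}/\varphi_\tau|^2)$ is harmonic in $z$. This function is nonpositive and vanishes at $z=0$, so it is zero. Thus the foliation is holomorphic. The same argument applies to $\eta^-$.

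The two foliations are transverse. They give local coordinates $(z_+,z_-)$ in which $\eta^\pm=g_\pm(z_\pm)\frac i2dz_\pm\wedge d\bar z_\pm$. Since $\eta^+\wedge\eta^-=dV$, both functions $\log g_\pm$ are harmonic. So $\Theta$ is flat and $\eta^\pm$ are parallel.

A compact flat orbifold is developable \cite[Ch.~III.$\mathcal G$]{BH}. By Bieberbach's theorem $Y=A/G$, and $\eta^\pm$ lift to constant forms on the torus $A$.
\end{proof}

\subsubsection{Almost every class}
Let $\Lambda$ be the K3 lattice. Consider triples $(\Omega,\alpha,\beta)$ in which $\Omega\in\Lambda_\bC$ is a normalized period vector, and $\alpha,\beta\in\Lambda_\bR$ are isotropic vectors orthogonal to $\Omega$ with $\alpha\cdot\beta=1$. They form a homogeneous space of $\mathrm O(3,19)$ with compact stabilizers, which carries an invariant measure. Almost every triple has $\Omega^\perp\cap\Lambda=0$. It then determines a marked K3 surface $X$ without curves on which $\alpha+\beta$ is a K\"ahler class. We refer to \cite{Huy} for this and for the Torelli theorems. The next statement is Theorem~\ref{thm:ae}.

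\begin{corollary}[Generic singularity]\label{cor:ae}
For almost every triple, $\alpha$ is recurrent and its current is singular.
\end{corollary}

\begin{proof}
The quotient by $\mathrm O(\Lambda)$ has finite measure. By Poincar\'e recurrence, for almost every triple there are $\lambda_n\to\infty$ and $g_n\in\mathrm O(\Lambda)$ with
\[
g_n(\Omega,\lambda_n\alpha,\lambda_n^{-1}\beta)\to(\Omega,\alpha,\beta).
\]
By the local Torelli theorem, $g_n\Omega$ is the period of a fiber $X_n\to X$ in the Kuranishi family of $X$. These surfaces have no curves, so their K\"ahler cones are their positive cones, and $g_n$ matches the cone of $X$ with that of $X_n$. By the global Torelli theorem $g_n$ is induced by an isomorphism $X\to X_n$. With $[\omega]=\alpha+\beta$, this is a return sequence with $X_\infty=X$. A K3 surface without curves has no Kummer structure, so Theorem~\ref{thm:recurrent} applies.
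\end{proof}

\begin{remark}[Recurrence is needed]
The K3 surfaces of Koike and Uehara \cite{KU} contain open sets filled by compact Levi-flat hypersurfaces. These carry smooth semipositive forms of square zero whose classes are irrational. See also Fu and Ouyang \cite{FO} for an irrational class containing several positive currents.
\end{remark}

\section{Canonical currents on projective surfaces}\label{sec:projective}

\paragraph{Outline}
In \S\ref{ssec:rays} we recall why irrational divisor classes are recurrent. Theorem~\ref{thm:recurrent} then shows that if the current is not singular, all limits of the ray are flat. In \S\ref{ssec:kummer} we deduce that the class itself is flat. Theorem~\ref{thm:wehler} is proved in \S\ref{ssec:wehler}.

\subsection{Rays in the ample cone}\label{ssec:rays}

\subsubsection{Setup}
Let $X$ and $\alpha$ be as in Theorem~\ref{thm:main}. Take $h=[\omega]$ in $\NS(X)_\bR$ with $\alpha\cdot h=1$, and put
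\[
c_\lambda=\lambda\alpha+\lambda^{-1}h\qquad(\lambda\ge1).
\]
These classes are ample, and $2\le c_\lambda^2\le2+h^2$. Let $\cP$ be the set of primitive integral nef classes of square zero. A sequence $\lambda_n\to\infty$ is \emph{thick} if $c_{\lambda_n}\cdot e$ is bounded away from zero, uniformly in $n$ and in $e\in\cP$.

For a class $c$ with $c^2>0$ we will use the Euclidean norm
\[
\|x\|_c^2=2(x\cdot c)^2/c^2-x^2 ,
\]
which satisfies $|x\cdot x'|\le\|x\|_c\|x'\|_c$.

\begin{lemma}[Thick sequences]\label{lem:thick}
\leavevmode
\begin{enumerate}
\item If $c_\lambda\cdot e=1$ for some $e\in\cP$, then $c_\lambda\cdot e'\ge1$ for all $e'\in\cP$.
\item Thick sequences exist.
\item Every thick sequence has a subsequence that is part of a return sequence with $X_n=X_\infty=X$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $e'\ne e$ we have $e\cdot e'\ge1$. The Hodge index theorem gives $2(c_\lambda\cdot e)(c_\lambda\cdot e')\ge c_\lambda^2\,(e\cdot e')\ge2$, which proves (1).

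Since $\alpha$ is irrational, $\alpha\cdot e>0$ for every $e\in\cP$, so $c_\lambda\cdot e\to\infty$. If $c_\lambda\cdot e<1$, we can increase $\lambda$ until $c_\lambda\cdot e=1$. So (2) follows from (1).

By Sterk's theorem \cite{Ste}, the ample cone is covered by the $\Aut(X)$-translates of a cone spanned by finitely many primitive integral nef classes $e_i$. Choose $s_n\in\Aut(X)$ with $c=(s_n)_*c_{\lambda_n}=\sum x_ie_i$ and $x_i\ge0$. Then $x_i\,(c\cdot e_i)\le c^2$. The factor $c\cdot e_i$ is bounded below, by thickness if $e_i^2=0$ and by the Hodge index theorem otherwise. So $c$ is bounded, and so are its two nef summands. This gives (3).
\end{proof}

\subsection{Flat classes}\label{ssec:kummer}

Call the set of exceptional curves of a Kummer structure a \emph{Kummer configuration}.

\begin{lemma}[Uniqueness of the configuration]\label{lem:config}
Let $e\ne0$ be a nef class with $e^2=0$ that is orthogonal to a Kummer configuration $\cC$. Then $e$ is flat, and $\cC$ is the only Kummer configuration orthogonal to $e$.
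\end{lemma}

\begin{proof}
The class $e$ comes from a $G$-invariant class on $A$ of square zero and positive degree. Such a class contains a constant semipositive form of rank one. So $e$ is flat. Any curve outside $\cC$ that is orthogonal to $e$ lifts to an elliptic curve in $A$ tangent to the kernel of this form.

If $e$ is irrational there is no such elliptic curve. Then $\cC$ is the set of all curves orthogonal to $e$.

If $e$ is rational, it defines a genus one fibration of $X$ induced by a linear fibration of $A$. We may assume that $G$ contains no translations. It preserves the holomorphic $2$-form and the kernel direction, so its linear parts are of the form $\mathrm{diag}(\epsilon,\epsilon^{-1})$. A reducible fiber comes from an elliptic curve with nontrivial stabilizer. It consists of the quotient of this curve, with three or four chains of exceptional curves attached by their ends. So $\cC$ is the set of components of reducible fibers that meet at most two other components.
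\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:thick} the class $\alpha$ is recurrent. Assume that its current is not singular. By uniqueness of the current and Lemma~\ref{lem:config}, it suffices to find a Kummer configuration orthogonal to $\alpha$.

Take a return sequence $(s_n,\lambda_n)$ from Lemma~\ref{lem:thick}. By Theorem~\ref{thm:recurrent} there is a Kummer configuration $\cC$ orthogonal to $a$ and $b$. Let $\cC_n=s_n^{-1}\cC$, and let $Z_n$ be the sum of its curves. Then $c_{\lambda_n}\cdot Z_n\to0$. If $\alpha\cdot Z_n=0$ for some $n$ we are done. Otherwise put $\mu_n=1/(\alpha\cdot Z_n)$. Then $\mu_n/\lambda_n\to\infty$, so
\begin{equation}\label{eq:exit}
\mu_n\,\alpha\cdot Z_n=1,\qquad\mu_n^{-1}h\cdot Z_n\to0 .
\end{equation}
In particular the curves of $\cC_n$ have bounded norm with respect to $c_{\mu_n}$. We derive a contradiction in each of two cases, passing to subsequences freely.

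Suppose first that $(\mu_n)$ is thick. It gives a return sequence $(s_n',\mu_n)$ with limits $a',b'$, which are orthogonal to a Kummer configuration $\cC'$. The curves of $s_n'\cC_n$ have bounded classes, so we may assume that this configuration is independent of $n$. By \eqref{eq:exit} it is orthogonal to $b'$ but not to $a'$. By Lemma~\ref{lem:config} it equals $\cC'$, which is a contradiction.

Suppose next that $c_{\mu_n}\cdot e_n\to0$ for some $e_n\in\cP$. Then the norm of $e_n$ with respect to $c_{\mu_n}$ tends to zero. Intersection numbers are integers, so $e_n$ is orthogonal to $\cC_n$ for large $n$. Choose $\mu_n'>\mu_n$ with $c_{\mu_n'}\cdot e_n=1$. This sequence is thick, and it gives $s_n'$, $a'$, $b'$ and $\cC'$ as before. The classes $(s_n')_*e_n$ are bounded, so we may assume that they equal a fixed $e$. Now
\[
b'\cdot e=\lim (\mu_n')^{-1}h\cdot e_n\le\lim c_{\mu_n}\cdot e_n=0 .
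\]
So $e$ is proportional to $b'$, and hence orthogonal to $\cC'$. By Lemma~\ref{lem:config}, $s_n'\cC_n=\cC'$. Since $a'$ is orthogonal to $\cC'$, this gives $\mu_n'\,\alpha\cdot Z_n\to0$, contradicting \eqref{eq:exit}.
\end{proof}

\begin{remark}[Ricci-flat metrics]
If $\alpha$ is not flat, then the Ricci-flat metrics $\omega_t$ in the classes $\alpha+t[\omega]$ tend to zero in measure as $t\to0$. Indeed, they converge weakly to $\eta$ by uniqueness. Any weak limit of $\min(1,\operatorname{tr}_\omega\omega_t)\,\omega^2$ is therefore dominated both by $\omega^2$ and by a singular measure.
\end{remark}

\subsection{Wedge products and Liouvillian points}\label{ssec:wehler}

\subsubsection{Setup}
Let $X$ be as in Theorem~\ref{thm:wehler}. It has no $(-2)$-curves. By \cite[Thm.~1]{FT3}, each nef divisor class $e$ of square zero has a canonical current $\eta_e$. The map $e\mapsto\eta_e$ is equivariant, homogeneous, and continuous for the uniform topology on potentials. For rational $e\neq 0$ the current $\eta_e$ has full support \cite[\S2.3]{FT4}. The condition in Theorem~\ref{thm:wehler}(2) means that
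\[
\liminf_{\lambda\to\infty}\ \inf_{e\in\cP}\,c_\lambda\cdot e=0 .
\]
It holds for almost every ray, by ergodicity of the geodesic flow.

\begin{proof}[Proof of Theorem~\ref{thm:wehler}(1)]
Let $\Gamma$ be a smooth ample curve and $(s_n,\lambda_n)$ a return sequence for $\alpha$. By uniqueness, the currents $\lambda_n^{-1}[s_n^{-1}\Gamma]$ converge to a positive multiple of $\eta_\alpha$. So each irrational canonical current has continuous potentials and is a limit of normalized smooth curves of fixed genus.

For two such currents $\eta,\eta'$, Dujardin's theorem \cite{Duj} says that the wedge product is geometric; see also \cite[\S8]{CDj}. This means that, up to arbitrarily small mass, $\eta\wedge\eta'$ is a sum of local products $S\wedge S'$. Here $S=\int[\Delta_\tau]\,d\nu(\tau)\le\eta$ is an integral of disjoint holomorphic graphs, $S'\le\eta'$ is of the same form, and $S\wedge S'$ is the integral of the intersections of the graphs.

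By the $\lambda$-lemma, the holonomy of the graphs $\Delta_\tau$ is quasiconformal, so it preserves null sets. Since $S$ is singular by Theorem~\ref{thm:main}, Fubini's theorem shows that $\nu$ is carried by a null set of a transversal. The union of the corresponding graphs is again null, and it carries $S\wedge S'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wehler}(2)]
Choose $\mu_n\to\infty$ and $e_n\in\cP$ with $c_{\mu_n}\cdot e_n\to0$. Each class occurs only finitely often among the $e_n$, so $h\cdot e_n\to\infty$. For large $n$ there is thus $\lambda_n<\mu_n$ with $c_{\lambda_n}\cdot e_n=1$, and $\lambda_n\ge h\cdot e_n\to\infty$. By Lemma~\ref{lem:thick} we get a return sequence $(s_n,\lambda_n)$, and we may assume that $(s_n)_*e_n=e$ is fixed. Then $a\cdot e=\lim\lambda_n\alpha\cdot e_n=0$, so $a$ is rational. By continuity $\lambda_n(s_n)_*\eta_\alpha\to\eta_a$.

Write $h=\frac12h^2\,\alpha+\beta$, so that $\beta$ is nef with $\beta^2=0$. The classes $(s_n)_*(\lambda_n\alpha+\lambda_n^{-1}\beta)$ converge to the ample class $a+b$. They therefore contain K\"ahler forms $\kappa_n\ge\omega/C$ with
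\[
\kappa_n=(s_n)_*(\lambda_n\eta_\alpha+\lambda_n^{-1}\eta_\beta)+dd^c\psi_n,\qquad\|\psi_n\|_\infty\le C .
\]

Suppose that $\eta_\alpha$ vanishes on a ball $U$. Then the forms $s_n^*\kappa_n$ have locally uniformly bounded potentials on $U$. By Lemma~\ref{lem:brody}, applied to lines, a subsequence of $s_n|_U$ converges locally uniformly. The limit preserves $dV$, so it is a local biholomorphism. Hence $s_n(U)$ contains a fixed ball for all large $n$. The current $\eta_a$ vanishes on this ball, which is impossible.
\end{proof}

\begin{remark}[Zassenhausian points]
It follows that all the rays with gaps constructed in \cite{FT4} project to bounded geodesics, in agreement with the expectation stated there.
\end{remark}

\begin{thebibliography}{BEGZ}

\bibitem[ABC]{ABC} G.~Alberti, S.~Bianchini, G.~Crippa, \emph{On the $L^p$-differentiability of certain classes of functions}, Rev. Mat. Iberoam. 30 (2014), 349--367.

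\bibitem[BB]{BB} E.~Bedford, D.~Burns, \emph{Holomorphic mapping of annuli in $\bC^n$ and the associated extremal function}, Ann. Scuola Norm. Sup. Pisa 6 (1979).

\bibitem[BEGZ]{BEGZ} S.~Boucksom, P.~Eyssidieux, V.~Guedj, A.~Zeriahi, \emph{Monge--Amp\`ere equations in big cohomology classes}, Acta Math. 205 (2010).

\bibitem[BH]{BH} M.~Bridson, A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[Can]{Can} S.~Cantat, \emph{Dynamique des automorphismes des surfaces K3}, Acta Math. 187 (2001).

\bibitem[CDj]{CDj} S.~Cantat, R.~Dujardin, \emph{Random dynamics on real and complex projective surfaces}, J. Reine Angew. Math. 802 (2023).

\bibitem[CD]{CD} S.~Cantat, C.~Dupont, \emph{Automorphisms of surfaces: Kummer rigidity and measure of maximal entropy}, J. Eur. Math. Soc. 22 (2020).

\bibitem[Cao]{Cao} J.~Cao, \emph{Dynamics on projective K3 surfaces: Herman rings}, arXiv:2609.38013.

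\bibitem[CT]{CT} T.~Collins, V.~Tosatti, \emph{K\"ahler currents and null loci}, Invent. Math. 202 (2015).

\bibitem[Dem]{Dem} J.-P.~Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992).

\bibitem[Duj]{Duj} R.~Dujardin, \emph{Sur l'intersection des courants laminaires}, Publ. Mat. 48 (2004).

\bibitem[FT1]{FT1} S.~Filip, V.~Tosatti, \emph{Smooth and rough positive currents}, Ann. Inst. Fourier 68 (2018).

\bibitem[FT2]{FT2} S.~Filip, V.~Tosatti, \emph{Kummer rigidity for K3 surface automorphisms via Ricci-flat metrics}, Amer. J. Math. 143 (2021).

\bibitem[FT3]{FT3} S.~Filip, V.~Tosatti, \emph{Canonical currents and heights for K3 surfaces}, Camb. J. Math. 11 (2023).

\bibitem[FT4]{FT4} S.~Filip, V.~Tosatti, \emph{Gaps in the support of canonical currents on projective K3 surfaces}, arXiv:2302.08633.

\bibitem[FO]{FO} X.~Fu, Z.~Ouyang, \emph{Rigid and nonrigid isotropic nef classes on K3 surfaces}, arXiv:2609.33632.

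\bibitem[Ghy]{Ghy} \'E.~Ghys, \emph{Holomorphic Anosov systems}, Invent. Math. 119 (1995).

\bibitem[Gro]{Gro} M.~Gromov, \emph{Topological invariants of dynamical systems and spaces of holomorphic maps I}, Math. Phys. Anal. Geom. 2 (1999).

\bibitem[Huy]{Huy} D.~Huybrechts, \emph{Lectures on K3 surfaces}, Cambridge University Press, 2016.

\bibitem[KT]{KT} R.~Kobayashi, A.~Todorov, \emph{Polarized period map for generalized K3 surfaces and the moduli of Einstein metrics}, Tohoku Math. J. 39 (1987).

\bibitem[KU]{KU} T.~Koike, T.~Uehara, \emph{A gluing construction of K3 surfaces}, arXiv:1903.01444.

\bibitem[MS]{MS} D.~McDuff, D.~Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.

\bibitem[SSV]{SSV} N.~Sibony, A.~Soldatenkov, M.~Verbitsky, \emph{Rigid currents on compact hyperk\"ahler manifolds}, arXiv:2303.11362.

\bibitem[Ste]{Ste} H.~Sterk, \emph{Finiteness results for algebraic K3 surfaces}, Math. Z. 189 (1985).

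\bibitem[Tos]{Tos} V.~Tosatti, \emph{Ricci-flat metrics and dynamics on K3 surfaces}, Boll. Unione Mat. Ital. 14 (2021).

\end{thebibliography}

\end{document}
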